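\documentclass[11pt]{article}
\usepackage{fullpage,algorithm,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\E}{\mathbb{E}}
\let\epsilon=\varepsilon
\newcommand{\Test}{\textsc{Test}}

\title{Optimal Compression of Public-Coin Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how far a two party protocol without private randomness can be compressed. Suppose the protocol has length $C$ and internal information cost $I$, and let $\lambda=\log\log(16C/I)$. We simulate it with constant error using $O(\lambda+I\lambda/\log\lambda)$ bits, improving on the previous bounds of $O(I\log C)$ and $O(I^2\log\log C)$. We also prove that this is optimal: the worst case cost is $\Theta(I\lambda/\log\lambda)$ when $I\ge32\log\lambda$, and $2^{\Theta(I)}$ otherwise. In particular, there is a \emph{deterministic} protocol whose information cost is exponentially smaller than the randomized communication needed to compute its one bit output. Our simulation is inspired by a multiplicative weights search for a longest common prefix that was developed for document exchange.
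\end{abstract}

\section{Introduction}

Interactive compression is a basic problem in communication complexity. Alice and Bob hold correlated inputs, and a protocol tells them to exchange $C$ bits, from which they learn only $I\ll C$ bits about each other's inputs. They wish to reach the same transcript with communication close to $I$. The simplest case is that of a deterministic protocol, or more generally one that uses only public coins. Here $I$ is the entropy of the transcript as seen by Alice plus its entropy as seen by Bob, so the problem asks for an interactive version of Huffman coding with side information.

Two incomparable bounds are known for this case. With constant error, one can compress to $O(I\log C)$ bits \cite{brody,pankratov} or to $O(I^2\log\log C)$ bits \cite{bmy}. These results leave open what the right bound is, and even whether any dependence on $C$ is needed. The known separations of information from communication \cite{gkr,raosinha} do not answer this, because their protocols use private coins to hide information. To our knowledge, compression of public-coin protocols to $O(I)$ bits had not been ruled out.

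We resolve the problem with two results. Let $\lambda=\log\log(16C/I)$. In Section~\ref{sec:upper} we give a simulation that uses $O(\lambda+I\lambda/\log\lambda)$ bits. Each player keeps weights on the possible transcripts. In each phase they spend $O(\lambda)$ bits, and the product of their two weights on the true transcript grows by a factor $\lambda^{\Omega(1)}$. The progress comes from a hash that is too short to tell either player whose weight has grown.

In Section~\ref{sec:lower} we prove a matching lower bound, which holds for deterministic protocols and even when only a Boolean output is required. For example, when $32\log\log\log C\le I\le C^{0.99}$, the optimal communication in the worst case is
\[
\Theta\left(I\cdot\frac{\log\log C}{\log\log\log C}\right).
\]
For smaller $I$ we show that $2^{\Omega(I)}$ bits are needed. Thus information and communication can be exponentially far apart without any private randomness.

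\subsection{Related Work}

Barak, Braverman, Chen and Rao \cite{bbcr} compress arbitrary protocols to $O(\sqrt{IC}\log C)$ bits, and Braverman \cite{braverman} to $2^{O(I)}$ bits; see \cite{weinstein} for a survey. Much better bounds hold for independent inputs \cite{kol,sherstov}. Deterministic protocols can be compressed to the entropy of the transcript as seen by an outside observer \cite{dw}, but that can be far larger than $I$. Brody et al.\ \cite{brody} and Pankratov \cite{pankratov} obtained the $O(I\log C)$ bound for public-coin protocols. The work closest to ours is that of Bauer, Moran and Yehudayoff \cite{bmy}, who proved the $O(I^2\log\log C)$ bound and showed that compression to the internal entropy is impossible without error. Like them, we use comparisons of depths in the protocol tree, which cost $O(\log\log C)$ bits, in order to avoid naming a depth.

Our protocol builds on an idea from the directory reconciliation paper of Mitzenmacher and Morgan \cite[Lemma 3.4]{mm}, which in turn draws on noisy binary search \cite{frpu,eks}. They find the longest prefix of one player's string that lies in the other player's tree. They treat short, inconclusive hashes as evidence for multiplicative weight updates, and they steer the search without paying to name each depth that it visits. We use such updates on the transcripts, with weights on both sides. We also use a longest prefix search of this kind on the binary expansions of the depths themselves. Our parameters differ from theirs, so we prove the version we need.

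Our lower bound compares the input distribution with one in which some correlations have been removed, a method of Ganor, Kol and Raz \cite{gkr} and Rao and Sinha \cite{raosinha}. Their inputs also agree up to a hidden index. Our hidden indices come from a distribution of the type used for the greater-than function \cite{viola,bw}. We extend the bound to large $I$ by round elimination \cite{mnsw}, using correlated sampling \cite{holenstein,bbcr} so that the eliminations add no error.

\section{Preliminaries}

The inputs $(X,Y)$ are drawn from a distribution $\mu$ with finite support. A protocol is a binary tree in which each internal node is owned by the player who speaks there, and its \emph{length} is the depth of the tree. A \emph{public-coin} protocol is a deterministic protocol selected by a shared random string $R$ that is independent of the inputs. If $\Pi$ is its transcript, its \emph{information cost} is
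\[
I(\Pi;X\mid Y,R)+I(\Pi;Y\mid X,R)=H(\Pi\mid Y,R)+H(\Pi\mid X,R).
\]
A \emph{randomized} protocol may use both public and private coins. When it computes a function, its output must be determined by the transcript and the public coins. Expected communication is taken over $\mu$ and all coins. By Markov's inequality, our upper bound for constant error also holds for worst case communication, with the error averaged over $\mu$.

\subsection{Known Protocols and Bounds}

We use the following three results.

\begin{theorem}[\cite{frpu}; see also \cite{bbcr}]\label{thm:frpu}
Given two strings of length $n$, Alice and Bob can find the first position where they differ, or learn that they are equal, using $O(\log(n/\delta))$ bits with error probability $\delta$.
\end{theorem}

This holds over any alphabet, since each symbol can first be hashed to $O(\log(n/\delta))$ bits.

\begin{theorem}[\cite{braverman}]\label{thm:braverman}
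A protocol with information cost at most $I$, where $I\ge1$, can be simulated with error $\epsilon$ using $2^{O(I/\epsilon)}$ bits.
\end{theorem}

\begin{theorem}[\cite{cg}]\label{thm:ip}
Computing the inner product modulo $2$ of two independent uniform $n$ bit strings with error at most $5/12$ requires length $\Omega(n)$.
\end{theorem}

\subsection{Hashing}

Every hash is a fresh, uniformly random function drawn from the public coins. If each player has a list of at most $s$ objects, then $O(s\log(s/\delta))$ bits of hashes let them decide, with error $\delta$, whether the lists intersect. If there is exactly one common object, each player also identifies it.

In our protocols every decision that affects the flow of control is announced, so the players stay in step even after a hashing error. A subroutine that exceeds its stated budget, or reaches an impossible state, is abandoned. We bound errors by a union bound along the execution in which no error occurs.

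\subsection{Notation}

Logarithms are base $2$. We write $[n]=\{1,\dots,n\}$ and $(d,d']=\{d+1,\dots,d'\}$, and $z_{\le d}$ for the length $d$ prefix of $z$. If $p$ is a distribution on strings of one length, $p(u)$ is the total weight of the strings with prefix $u$. Total variation distance is written $\|P-P'\|$. Given $1\le I\le C$ we set
\[
\lambda=\log\log(16C/I)\ge2 .
\]

\section{Compression Protocol}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $\pi$ be a public-coin protocol of length at most $C$ and information cost at most $I$ under $\mu$, and let $0<\epsilon<1/2$. There is a public-coin protocol with expected communication
\[
O\left(\lambda+\frac{I\lambda}{\log\lambda}+\log\frac1\epsilon\right)
\]
in which, for every input in the support of $\mu$ and every value of the coins of $\pi$, both players output the transcript of $\pi$ with probability at least $1-\epsilon$.
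\end{theorem}

We recover the transcript in blocks of $W$ bits. Let Alice and Bob hold distributions $p$ and $q$ on $\{0,1\}^W$. We call $(p,q,z)$ an \emph{instance} if
\begin{enumerate}
\item[(I1)] $z\in\{0,1\}^W$ has $p(z)>0$ and $q(z)>0$;
\item[(I2)] every $u$ with $p(u)>0$ and $q(u)>0$ is a prefix of $z$;
\item[(I3)] $p(u0),p(u1)>0$ only if $|u|$ is odd, and $q(u0),q(u1)>0$ only if $|u|$ is even.
\end{enumerate}
These conditions depend only on the supports of $p$ and $q$. Fix $k=\max\{8,\lceil(\log\lambda)/4\rceil\}$. Most of the work is in the next lemma.

\begin{lemma}\label{lem:phase}
Let $W\ge2$ be a power of two with $\log\log W\le\lambda+1$. There is an $O(\lambda)$ bit protocol, called a \emph{phase}, that on any distributions $p,q$ ends in one of two announced ways.
\begin{itemize}
\item \emph{Proposal:} each player selects a string in the support of his or her own distribution.
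\item \emph{Update:} the distributions are replaced by $p'\ge p/2$ and $q'\ge q/2$, with the same supports.
\end{itemize}
If $(p,q,z)$ is an instance, then with probability at least $0.99$ either both players propose $z$, or they make an update with $p'(z)q'(z)\ge2^{k-3}p(z)q(z)$.
\end{lemma}

Before proving the lemma we show how it gives the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $N=\lceil I/\log\lambda\rceil$, and let $W$ be the least power of two that is at least $\max\{2,2C/N\}$. Then $W\le(16C/I)^2$, so $\log\log W\le\lambda+1$. Fix the coins of $\pi$. By inserting zeros we may assume that every transcript has length $NW$, with Alice sending the odd bits and Bob the even bits. This does not change the information cost. Fix $(x,y)$ in the support of $\mu$, and let $z$ be its transcript.

For each sequence $\sigma$ of fewer than $N$ blocks that is possible given $X=x$, Alice keeps a distribution $p_\sigma$. Initially it is the distribution of the next block given $X=x$ and $\sigma$. Bob keeps $q_\sigma$ in the same way. A string that is possible given $X=x$ and also given $Y=y$ obeys both players' strategies, so it is a prefix of $z$. Also, Alice's own bits are determined by $x$ and the past, and likewise for Bob. Hence if $\sigma$ is a prefix of $z$, then $p_\sigma$, $q_\sigma$ and the next block of $z$ form an instance.

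The players hold strings $\sigma_A$ and $\sigma_B$ of equal length, initially empty, and repeat the following iteration.
\begin{enumerate}
\item Compare $7$ bit hashes of $\sigma_A$ and $\sigma_B$. If they differ, delete the last block of both strings.
\item If the hashes agree and the strings have fewer than $N$ blocks, run a phase on $p_{\sigma_A}$ and $q_{\sigma_B}$. If it ends in a proposal, each player appends his or her proposed block.
\end{enumerate}
Updates are kept even when blocks are deleted. The $i$th time that the strings reach $N$ blocks, the players halt and output them if the next $i+\lceil\log(1/\epsilon)\rceil$ comparisons all agree.

Each player's string is always possible given that player's input, so equal strings are prefixes of $z$. The error probability is therefore at most $\sum_{i\ge1}2^{-i}\epsilon=\epsilon$.

To bound the communication, let $\sigma_j=z_{\le jW}$, let $z^{j}$ be the block of $z$ that follows $\sigma_j$, and put
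\[
\Phi=\sum_{j=0}^{N-1}\log\frac1{p_{\sigma_j}(z^j)\,q_{\sigma_j}(z^j)}.
\]
Let $a$ be the number of leading blocks on which $\sigma_A$ and $\sigma_B$ agree, and let $b$ be the number of remaining blocks. Our potential is $\Psi=\Phi/k+(N-a)+b\ge0$.

No iteration raises $\Psi$ by more than $1$, because $a$ never decreases and an update raises $\Phi$ by at most $2$. If $b>0$, then with probability at least $0.99$ a block is deleted and $\Psi$ falls by $1$. If $b=0$ and $a<N$, then with probability at least $0.99$ Lemma~\ref{lem:phase} lowers $\Psi$ by $1$ or by at least $(k-3)/k\ge5/8$. In both cases the expected decrease is at least $1/2$.

Let $T$ be the number of iterations until $a=N$ or the players halt. It follows that $\E T\le2(N+\Phi_0/k)$, where $\Phi_0$ is the initial value of $\Phi$. These iterations cost $O(\lambda)$ bits each, and afterwards there are only $O(T+\log(1/\epsilon))$ comparisons. By the chain rule,
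\[
\Phi_0=\log\frac1{\Pr[\Pi=z\mid X=x]}+\log\frac1{\Pr[\Pi=z\mid Y=y]}.
\]
The average of $\Phi_0$ over $\mu$ and the coins of $\pi$ is at most $I$. Since $k=\Theta(\log\lambda)$, the bound follows.
\end{proof}

We now describe a phase; the steps are listed in Algorithm~\ref{alg:phase}. Let $Q=2^k$. The \emph{rank} of a string $u$ is $\lfloor Qp(u)\rfloor$ for Alice and $\lfloor Qq(u)\rfloor$ for Bob. A string is \emph{heavy} for a player if its rank is positive, and \emph{light} otherwise. A heavy string $u$ with $|u|<W$ is a \emph{break} if both $u0$ and $u1$ have smaller rank, and then $|u|+1$ is a \emph{break position} of that player.

For a depth $d$ that both players know, $\Test(d)$ decides whether some string of length $d$ is heavy for both. Each has at most $Q$ such strings, so this is a comparison of two short lists. In an instance, the only possible common string is $z_{\le d}$. Hence $\Test(d)$ succeeds exactly when $d<e$, where $e\ge1$ is the least depth at which $z_{\le e}$ is light for some player ($e=W+1$ if there is none).

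The players cannot afford to find $e$, as it takes $\log W$ bits to write down. Instead they find an interval around $e$ in which one of them, say Bob, has no break position. Bob can then predict $z$ across this interval with confidence. If his prediction is wrong, $z$ lies in a set to which he gives little weight. If it is right, a short hash of it confines $z$ to a set to which Alice gives little weight. Each player moves half of the weight onto his or her small set. One of them gains about $k$ bits, and the other loses at most one.

\begin{algorithm}[ht]
\caption{One phase. Alice inputs $p$ and Bob inputs $q$.}\label{alg:phase}
\begin{enumerate}
\item Alice and Bob: run $\Test(W)$. If it succeeds, propose the common string and stop.
\item Alice and Bob: apply Lemma~\ref{lem:isolate} to the two sets of break positions, answering its queries with $\Test$. This gives an interval $(d,d']$ and a player with no break position in it. Suppose it is Bob; the other case is symmetric.
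\item Alice and Bob: run $\Test(d)$ to identify the common heavy string $u$ of length $d$.
\item Bob: extend $u$ to a string $v$ of length $d'$ and the same rank. Send a $(k+8)$ bit hash $h(v)$.
\item Bob: let $E_B$ be the set of strings that extend $u$ but not $v$. Set $q'=\frac12q+\frac12q(\cdot\mid E_B)$.
\item Alice: let $E_A=\{s: h(s_{\le d'})=h(v)\}$. Set $p'=\frac12p+\frac12p(\cdot\mid E_A)$.
\end{enumerate}
A player whose set has weight zero makes no change. If the phase is abandoned, it ends with the update $p'=p$, $q'=q$.
\end{algorithm}

\begin{lemma}\label{lem:ranks}
Each player has at most $Q^2$ break positions, and in an instance no position is a break position of both. If $u$ is heavy for Bob, $|u|=d$, and Bob has no break position in $(d,d']$, then $u$ has an extension $v$ of length $d'$ with the same rank. In particular $q(v)\ge1/Q$ and $q(u)-q(v)<1/Q$. The same holds for Alice.
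\end{lemma}

\begin{proof}
Of two breaks with the same rank, neither is a prefix of the other. So there are at most $Q$ breaks of each of the $Q$ positive ranks. Both children of a break have positive weight, since otherwise one child would inherit its rank. By (I3), Alice's break positions are then even and Bob's are odd. Finally, a heavy string that is not a break has a child of the same rank, and following such children from $u$ gives $v$.
\end{proof}

Step 2 is the expensive one. Finding a number between a number of Alice's and a number of Bob's in $[W]$ takes $O(\lambda)$ bits by Theorem~\ref{thm:frpu}. The players have many break positions, yet can pay this price only a constant number of times. We show that it suffices to pay it once, for the following longest prefix search. Its proof is in Appendix~\ref{app:prefix}.

\begin{lemma}\label{lem:prefix}
Suppose Alice has a nonempty set of at most $r$ strings and Bob has a string $w$, all of the same known length $n\le2^{\lambda+1}$. With error $\delta$ and $O(\lambda+r\log(r\lambda/\delta))$ bits, both can learn the longest prefix of $w$ that is a prefix of one of Alice's strings.
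\end{lemma}

\begin{lemma}\label{lem:isolate}
Suppose Alice and Bob hold disjoint sets of at most $r$ points of $[W]$, with $W$ as in Lemma~\ref{lem:phase}. Let $e\in[W]$ be unknown, and suppose they may query whether $e\le d$ for any $d$ that both know. With error $\delta$, at most $6r$ queries and $O(\lambda+r\log(r\lambda/\delta))$ bits, they can both learn an interval containing $e$, together with a player who has no point in it.
\end{lemma}

\begin{proof}
Let $L=\log W$, and identify $j\in[W]$ with the $L$ bit expansion of $j-1$. For a string $w$, let $J(w)$ be the interval of points with prefix $w$. The players maintain a common string $u$ with $e\in J(u)$, initially empty, and repeat the following step.

If a player has no point in $J(u)$, that player says so and they are done. Otherwise, let $w_A$ be the longest common prefix of Alice's points in $J(u)$, and define $w_B$ in the same way. The lengths $|w_A|$ and $|w_B|$ are $O(\lambda)$ bit numbers, and the players apply Theorem~\ref{thm:frpu} to their binary expansions. If they are equal, let $\ell$ be their value. If not, let $\ell$ consist of their common leading bits, then a one, then zeros. Both players know $\ell$, and it lies between the two lengths. By symmetry assume
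\[
|u|\le|w_A|\le\ell\le|w_B| .
\]
Let $w$ be the length $\ell$ prefix of $w_B$, so that all of Bob's points in $J(u)$ lie in $J(w)$. Bob sends a hash of $w$, and Alice compares it with the length $\ell$ prefixes of her points in $J(u)$.

\emph{Case 1: there is no match.} They use Lemma~\ref{lem:prefix} to learn the longest prefix of $w$ shared with one of these points. Its length is at least $|u|$ and less than $\ell$. Bob sends the next bit of $w$, which extends this prefix to a common string $w'$. The interval $J(w')$ contains all of Bob's points in $J(u)$ and none of Alice's. Its endpoints cut $J(u)$ into at most three intervals, each of which is free of one player's points. Two queries find the one containing $e$, and they are done.

\emph{Case 2: there is a match.} Now both know $w$. Since $J(w)$ has a point of each player and their sets are disjoint, $\ell<L$. Three queries determine whether $e$ is left of $J(w)$, in $J(w0)$, in $J(w1)$, or right of $J(w)$. In the first and last cases they are done, since that part of $J(u)$ has no point of Bob's. Otherwise they replace $u$ by $w0$ or $w1$. The new $u$ is longer than $w_A$, so $J(u)$ loses at least one of Alice's points.

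Every step but the last removes a point, so there are at most $2r$ steps. Allowing error $O(\delta/r)$ in each, a step costs $O(\log(r\lambda/\delta))$ bits, apart from the single use of Lemma~\ref{lem:prefix}.
\end{proof}

We can now analyze the whole phase.

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
We run Algorithm~\ref{alg:phase} with $r=Q^2$, and set the errors so that Steps 1 to 3 are all correct except with probability $1/200$. There are $O(Q^2)$ tests of $O(Q\log Q)$ bits each. The total communication is $O(\lambda+Q^3\log(Q\lambda))$, which is $O(\lambda)$ because $Q=O(\lambda^{1/4})$. The claims that hold for arbitrary $p,q$ are immediate from the algorithm.

Now let $(p,q,z)$ be an instance, and suppose Steps 1 to 3 are correct. If $\Test(W)$ succeeds, both players propose $z$. Otherwise $d<e\le d'$ and $u=z_{\le d}$, and Lemma~\ref{lem:ranks} supplies $v$.

If $v$ is not a prefix of $z$, then $z\in E_B$ and $q(E_B)<1/Q$. Hence $q'(z)\ge Qq(z)/2$, while $p'(z)\ge p(z)/2$.

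If $v$ is a prefix of $z$, then $z\in E_A$. Since $d'\ge e$ and $v$ is heavy for Bob, it is light for Alice, so $p(v)<1/Q$. The strings in $E_A$ that do not extend $v$ have expected weight at most $2^{-k-8}$ under $p$. By Markov's inequality, $p(E_A)\le2/Q$ except with probability $1/256$. Then $p'(z)\ge Qp(z)/4$, while $q'(z)\ge q(z)/2$.

In both cases the product grows by at least $Q/8=2^{k-3}$. The total failure probability is at most $1/200+1/256<0.01$.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For all sufficiently large $I$ and all $C\ge I$, there are a Boolean function $f$, a distribution $\mu$, and a deterministic protocol for $f$ of length at most $C$ and information cost at most $I$, with the following property. Every randomized protocol that computes $f$ with error at most $1/3$ under $\mu$ has expected communication
\[
\Omega\left(\min\left\{2^{I/16},\ \frac{I\lambda}{\log\lambda}\right\}\right).
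\]
\end{theorem}

A simulation of this protocol computes $f$ with one more bit. Theorems~\ref{thm:upper} and~\ref{thm:braverman} therefore give the following.

\begin{corollary}\label{cor:tight}
Let $I$ be sufficiently large and $C\ge I$. The communication needed to simulate, with error $1/3$, the hardest public-coin protocol of length at most $C$ and information cost at most $I$ is $\Theta(I\lambda/\log\lambda)$ if $I\ge32\log\lambda$, and $2^{\Theta(I)}$ otherwise.
\end{corollary}

\subsection{The Hard Distribution}

Each player will hold a long string, the \emph{handle}, that forks into $D$ \emph{branches}. One branch on each side is real, and the two real paths spell the same string. A common depth between the two forks would let the players identify Alice's real branch cheaply. We place the forks so that such a depth is hard to find.

Fix an integer $c\ge24$, and set
\[
t=\lceil8+5\log c\rceil\le7\log c,\qquad D=2^t\ge256c^5,\qquad K=2^{4c},\qquad n=K^K .
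\]
Draw digits $s=(s_1,\dots,s_K)$ uniformly from $\{0,\dots,K-1\}^K$ and, independently, a uniform level $\ell\in[K]$. In base $K$, let
\[
\alpha=s_1\cdots s_{\ell-1}0\cdots0,\qquad \beta=s_1\cdots s_K,
\]
both with $K$ digits. Thus $0\le\alpha\le\beta<n$.

We define distributions $\mu_m$ recursively. Under $\mu_0$ the inputs are independent uniform bits. To sample from $\mu_m$, independently draw $(\ell,s)$, a uniform string $z\in[D]^{2n}$, and $(X',Y')\sim\mu_{m-1}$. Let $u=z_{2\alpha+1}$ and $v=z_{2\beta+2}$. The inputs are
\[
X=\big(\ell,\alpha,z_{\le2\alpha},A_1,\dots,A_D\big),\qquad
Y=\big(\beta,z_{\le2\beta+1},B_1,\dots,B_D\big).
\]
The real branches are $A_u=(z_{>2\alpha+1},X')$ and $B_v=(z_{>2\beta+2},Y')$. Every other $A_i$ is drawn independently, and consists of a uniform string of the same length as in $A_u$ together with an independent sample from the distribution of $X'$. The other $B_j$ are drawn in the same way. We write $Z=(\ell,s,z)$.

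In the protocol $\pi_0$, both players send their bits and the output is the XOR. In $\pi_m$ they first spell out $z$, with Bob sending the odd symbols and Alice the even symbols. A player reads from the handle until the fork, receives the symbol at the fork from the other player, and then reads from the branch it names. They then run $\pi_{m-1}$ on the inputs stored in these branches, which are $X'$ and $Y'$.

Let $f_m$ be the output of $\pi_m$. Under $\mu_m$ we have $f_m(X,Y)=f_{m-1}(X',Y')$, and this is an unbiased bit. The length of $\pi_m$ is $2ntm+2\le m2^{2^{5c}}$. Given either input, at most $2D^m$ transcripts are possible under $\mu_m$. So the information cost is at most $2(tm+1)\le16m\log c$.

The lower bound follows by repeatedly applying one lemma.

\begin{lemma}\label{lem:elim}
Let $m\ge1$. If a randomized protocol computes $f_m$ under $\mu_m$ with error at most $1/3$ and expected communication $S$, then a randomized protocol computes $f_{m-1}$ under $\mu_{m-1}$ with the same error and expected communication at most $S-c/8$.
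\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $c=\min\{\lfloor\lambda/5\rfloor,\lfloor2^{I/16}\rfloor\}$. If $c<24$, then $\lambda<120$ since $I$ is large, and the claimed bound is $O(I)$. In that case take the inner product of $(\lfloor I\rfloor-1)$ bit strings with its trivial protocol. Cutting off any protocol at $12$ times its expected communication adds error at most $1/12$, so Theorem~\ref{thm:ip} applies.

Otherwise let $m=\lfloor I/(16\log c)\rfloor\ge1$, and take $f_m$, $\mu_m$ and $\pi_m$. The information cost is at most $I$, and the length is at most $(I/16)2^{2^\lambda}=C$. Applying Lemma~\ref{lem:elim} $m$ times shows that $S\ge mc/8$. If $c=\lfloor2^{I/16}\rfloor$, this is $\Omega(2^{I/16})$. If $c=\lfloor\lambda/5\rfloor$, it is $\Omega(I\lambda/\log\lambda)$, because $m\ge I/(32\log\lambda)$.
\end{proof}

\subsection{Eliminating a Stage}

We first show that $c$ bits say almost nothing about $(X',Y')$. The difficulty is that Alice's real branch overlaps Bob's handle. The next lemma shows that bounded functions of the two inputs hardly notice the overlap. For functions of a uniform $z\in[D]^{2n}$, write $\langle H,G\rangle=\E_z[H(z)G(z)]$, and let $E_j$ denote conditional expectation given $z_{\le2j}$. The proof is in Appendix~\ref{app:overlap}.

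\begin{lemma}\label{lem:overlap}
Let $H,G:[D]^{2n}\to[0,1]$, where the function $H$ is determined by $(\ell,\alpha)$, the function $G$ is determined by $\beta$, and $G(z)$ depends only on $z_{\le2\beta+1}$. Then
\[
\E_{\ell,s}\langle H,G\rangle\le\E_{\ell,s}\langle E_\alpha H,E_\alpha G\rangle+2/\sqrt K .
\]
\end{lemma}

\begin{lemma}\label{lem:fresh}
Let $M$ be the transcript under $\mu_m$ of a $c$ bit protocol that uses only private coins. Let $P$ be the conditional distribution of $M$ given $(Z,X',Y')$. There are distributions $\omega_Z$ on $\{0,1\}^c$, depending only on $Z$ and the protocol, such that
\[
\E_{Z,X',Y'}\|P-\omega_Z\|\le\frac1{4c^2}.
\]
\end{lemma}

\begin{proof}
For each $w\in\{0,1\}^c$ we can write $\Pr[M=w\mid X,Y]=\phi_w(X)\psi_w(Y)$, with both factors in $[0,1]$. Let $F_w$ be the average of $\phi_w$ over Alice's branches other than $A_u$. It is a function of $(\ell,\alpha,z,X')$. Let $\bar F_w$ be the average of $\phi_w$ when all $D$ branches are drawn independently. It is a function of $(\ell,\alpha,z_{\le2\alpha})$. Define $G_w$ and $\bar G_w$ from $\psi_w$ in the same way.

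Then $P(w)=F_wG_w$. We take $\omega_Z(w)=\bar F_w\bar G_w$, the distribution of the transcript when the handles come from $Z$ and all branches are independent. Writing $x^+=\max\{x,0\}$, we have
\begin{equation}\label{eq:split}
\|P-\omega_Z\|=\sum_w(\bar F_w\bar G_w-F_wG_w)^+
\le\sum_w(\bar F_w-F_w)^+\bar G_w+\sum_w\bar F_w(\bar G_w-G_w)^+ .
\end{equation}

Both sums are bounded using the following observation. Fix $(\ell,\alpha,z_{\le2\alpha})$ and draw Alice's branches independently. Draw Bob's input from any distribution, independently of those branches, and let $\hat G_w$ be the mean of $\psi_w$. In this experiment the transcript has distribution $\bar F_w\hat G_w$, and given $A_u$ it has distribution $F_w\hat G_w$. The branches are independent, so their mutual informations with the transcript sum to at most $c$. Pinsker's inequality and concavity then give
\begin{equation}\label{eq:shearer}
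\sum_w\E_{u,A_u}\big[(\bar F_w-F_w)^+\big]\,\hat G_w\le\sqrt{c/D},
\end{equation}
where $u$ is uniform. The same holds with the players exchanged.

For the second sum in \eqref{eq:split}, fix $(\ell,s,z_{\le2\beta+1})$. This determines $\bar F_w$, and leaves $(v,B_v)$ with its original distribution. By Bob's version of \eqref{eq:shearer}, the expectation of this sum is at most $\sqrt{c/D}$.

For the first sum, let $H_w(z)=\E_{X'}(\bar F_w-F_w)^+$. This function is determined by $(\ell,\alpha)$. Applying Lemma~\ref{lem:overlap} to each $w$ bounds the expectation of the sum by
\[
\E_{\ell,s}\sum_w\langle E_\alpha H_w,E_\alpha\bar G_w\rangle+2^{c+1}/\sqrt K .
\]
Fix $(\ell,s,z_{\le2\alpha})$. Then $E_\alpha H_w=\E_{u,A_u}(\bar F_w-F_w)^+$, and $E_\alpha\bar G_w$ is the mean of $\psi_w$ when the rest of Bob's input is drawn afresh. So \eqref{eq:shearer} bounds the first term by $\sqrt{c/D}$.

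In total we get $2\sqrt{c/D}+2^{c+1}/\sqrt K\le1/(8c^2)+2^{1-c}\le1/(4c^2)$.
\end{proof}

It would be natural to replace the first $c$ bits by a public sample from $\omega_Z$. However, the errors would add up over the $m$ stages. We instead let the players check the sample and reject it, which makes the simulation exact.

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
Let $\rho$ be the given protocol and $R$ its public coins. Let $M$ be its first $c$ bits, padded with zeros if it halts earlier. For each value of $R$, Lemma~\ref{lem:fresh} gives distributions $P$ and $\omega=\omega_{Z,R}$. Their expected distance is at most $\eta=1/(4c^2)$.

Let $\theta$ be the probability that $\rho$ halts within $c$ bits. If $M$ were drawn from $\omega$, it would be independent of the unbiased bit $f_{m-1}(X',Y')$, and half of these early outputs would be wrong. The quantity $\mathbf 1[\text{early}]\,(\mathbf 1[\text{wrong}]-1/2)$ would then have mean zero, so its true mean is at least $-\eta$. Hence $1/3\ge\theta/2-\eta$, and $\theta\le3/4$. The first $c$ bits thus account for at least $c/4$ of the expected communication of $\rho$.

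Given $(X',Y')\sim\mu_{m-1}$, the players can sample $Z$ and $R$ publicly, sample their other branches privately, and run $\rho$. This computes $f_{m-1}$ with the same error and cost. Fix $Z$ and $R$. By conditioning each player's private randomness on the transcript so far, we may describe this protocol as follows: at each node the owner sends $1$ with a probability determined by the node and by his or her own input, $X'$ or $Y'$.

Generate the first $c$ bits from public uniform thresholds $\tau_1,\dots,\tau_c\in[0,1]$, where bit $i$ is $1$ exactly when $\tau_i$ is below the owner's probability. The result $M$ has distribution $P$. Using the same thresholds with the conditional probabilities of $\omega$ gives a string $M^*$, which both players know. Each player checks whether he or she would have sent the bit of $M^*$ at every node along $M^*$ that he or she owns, and announces the answer with one bit. If both agree, then $M=M^*$ and they skip these bits. Otherwise they send $M$ as usual. In either case they continue $\rho$ from $M$, so the distribution of the output is unchanged.

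The probability that $M$ and $M^*$ first differ at position $i$ is at most
\[
\sum_{|w|=i-1}P(w)\,\big|P(1\mid w)-\omega(1\mid w)\big|
\le\sum_{|w|=i-1}\Big(|P(w1)-\omega(w1)|+|P(w)-\omega(w)|\Big)\le4\|P-\omega\| .
\]
So on average $\Pr[M\ne M^*]\le4c\eta=1/c$, and producing $M$ costs at most $2+c\cdot(1/c)=3$ bits in expectation. The saving is at least $c/4-3\ge c/8$.
\end{proof}

\section{Conclusion}

We have found the cost of compressing public-coin protocols, up to a constant factor when $I\ge32\log\lambda$ and up to a constant in the exponent otherwise. An interactive Huffman code with side information must pay an overhead of order $\lambda/\log\lambda$. This is the price of repeatedly agreeing on a depth in the protocol tree: each agreement takes about $\lambda$ bits, and each can be made to yield about $\log\lambda$ bits of progress. Our simulation uses many rounds, and it assumes that the players can compute conditional probabilities of transcripts. It would be interesting to know the best tradeoff between rounds and communication, and which classes of protocols can be compressed this well in polynomial time.

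\appendix

\section{Missing Proof for the Compression Protocol}\label{app:prefix}

\begin{proof}[Proof of Lemma~\ref{lem:prefix}]
Append a symbol at position $n+1$ on which $w$ differs from all of Alice's strings. Choose $\kappa=O(\log(r\lambda/\delta))$ so that $(r+\lambda+3)(r+1)2^{-\kappa}\le\delta$. The players maintain an interval $(i,j]$, initially $(0,n+1]$, and Alice maintains one of her strings $a$. The invariant is that $a_{\le i}=w_{\le i}$, while none of her strings agrees with $w$ on the first $j$ positions. When $j=i+1$ the answer is $a_{\le i}=w_{\le i}$, which both players know.

In each iteration they cut $(i,j]$ into at most $2^\kappa$ pieces of length at most $\lceil(j-i)/2^\kappa\rceil$. Treating pieces as symbols, they use Theorem~\ref{thm:frpu} with error $2^{-\kappa}$ to find the first piece $(i',j']$ on which $a$ and $w$ differ. Bob sends a $\kappa$ bit hash of $w_{\le j'}$, and Alice compares it with the length $j'$ prefixes of all her strings.
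\begin{itemize}
\item If some string matches, Alice makes it the new $a$, and the interval becomes $(j',j]$.
\item If none matches, the interval becomes $(i',j']$.
\end{itemize}
In the absence of errors, both outcomes preserve the invariant. The first strictly lengthens the common prefix of $a$ and $w$, so it occurs at most $r-1$ times. The second occurs at most $\lceil\log(n+1)/\kappa\rceil\le\lceil(\lambda+2)/\kappa\rceil$ times. Each iteration costs $O(\kappa)$ bits and errs with probability at most $(r+1)2^{-\kappa}$. The total cost is $O(\lambda+r\kappa)$, and the total error is at most $\delta$.
\end{proof}

\section{Missing Proof for the Lower Bound}\label{app:overlap}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Let $\gamma=s_1\cdots s_\ell0\cdots0$ in base $K$, and let $\gamma'=\gamma+K^{K-\ell}$. Then $\alpha\le\gamma\le\beta<\gamma'\le n$, and so $G=E_{\gamma'}G$. The operators $E_j$ are nested orthogonal projections, which gives
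\[
\langle H,G\rangle=\langle E_\alpha H,E_\alpha G\rangle+\langle H,(E_\gamma-E_\alpha)G\rangle+\langle(E_{\gamma'}-E_\gamma)H,G\rangle .
\]
Since $\|H\|_2,\|G\|_2\le1$, the last two terms are at most $\|(E_\gamma-E_\alpha)G\|_2$ and $\|(E_{\gamma'}-E_\gamma)H\|_2$ respectively.

For the first of these, fix $s$, which fixes $G$. As $\ell$ ranges over its $K$ equally likely values, the intervals $(\alpha,\gamma]$ are disjoint. The functions $(E_\gamma-E_\alpha)G$ are therefore orthogonal components of $G$, and their squared norms sum to at most $1$. By Cauchy--Schwarz, their average norm is at most $1/\sqrt K$.

For the second, fix $(\ell,\alpha)$, which fixes $H$. The digit $s_\ell$ is still uniform, and its $K$ values give disjoint intervals $(\gamma,\gamma']$. The same argument bounds the average of $\|(E_{\gamma'}-E_\gamma)H\|_2$ by $1/\sqrt K$.
\end{proof}

\end{document}
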